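\documentclass[reqno, 12pt]{amsart}

\usepackage{amsthm,amssymb,amsfonts}
\usepackage{fullpage}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\leg}[2]{\genfrac{(}{)}{}{}{#1}{#2}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title{Runs and rational approximations for modular forms modulo $\ell$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that, modulo any integer and on any arithmetic progression, the partition function either vanishes identically or changes value in every interval $[X,(2+\varepsilon)X]$ with $X$ large. This comes from a Roth-type inequality, with constants independent of weight, level and prime, for reductions of modular forms with poles. In particular, every non-constant such reduction has rational approximation exponent at most $26$.
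\end{abstract}
\maketitle

\section{Introduction}
The partition function $p(n)$ counts the ways of writing $n$ as a non-increasing sum of positive integers. Its generating function is
\[
\sum_{n\geq 0}p(n)q^n=\prod_{n\geq1}\frac{1}{1-q^n}=1+q+2q^2+3q^3+5q^4+7q^5+11q^6+15q^7+22q^8+\cdots,
\]
and one sees that $p(n)$ is odd for all $3\leq n\leq 7$. How long can such a run be? The computations of Parkin and Shanks \cite{PS} suggest that the parities behave like independent coin tosses, so that a run starting at $X$ should have length $O(\log X)$.

Proven results are much weaker. Kolberg \cite{Ko} showed that every run is finite, and Newman \cite{Ne} showed that $p(n)$ is not eventually periodic modulo any $m\geq 2$. Ono \cite{On1} and Radu \cite{Ra} proved Subbarao's conjecture that both parities occur infinitely often in every arithmetic progression. Ono and Swaminathan \cite{OS} did the same for certain quadratic progressions, and Ono \cite{On2} determined the first index of each parity in them. Wang \cite{Wa} recently proved that each parity occurs
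\begin{equation}\label{wang}
\gg \frac{X^{3/4}}{\log X\log\log X}
\end{equation}
times up to $X$. For weakly holomorphic forms of half-integral weight, Bella\"iche, Green and Soundararajan \cite{BGS} gave the lower bound
\begin{equation}\label{bgs}
\gg \frac{\sqrt X}{\log\log X}
\end{equation}
for the number of coefficients up to $X$ which are non-zero modulo a prime.

These estimates say little about where the values lie: \eqref{wang} supplies one in $[X,X^{4/3+\varepsilon}]$, and \eqref{bgs} supplies one in $[X,X^{2+\varepsilon}]$. Here we obtain intervals of the size appearing in Bertrand's postulate, for all moduli and all progressions at once.

\begin{theorem}\label{thmp}
For each $\varepsilon>0$ there is a constant $c=c(\varepsilon)$ with the following property. If $m\geq2$, $0\leq\beta<t$ and $X\geq(2t)^c$, then exactly one of the following holds:
\begin{itemize}
\item[$(i)$] We have $p(n)\equiv0\pmod m$ for all $n\equiv\beta\pmod t$.
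\item[$(ii)$] There are $n,n'\in[X,(2+\varepsilon)X]$ with $n\equiv n'\equiv\beta\pmod t$ and
\[
p(n)\not\equiv p(n')\pmod m.
\]
\end{itemize}
\end{theorem}

\begin{remark}
Radu \cite{Ra} proved that $(i)$ never holds when $m=2$ or $m=3$. So for $X\geq(2t)^c$, every residue class modulo $t$ contains indices in $[X,(2+\varepsilon)X]$ at which $p(n)$ is even, at which it is odd, and at which it is prime to $3$. When $m$ is prime to $6$, alternative $(i)$ does occur for suitable progressions \cite{AO}.
\end{remark}

A long run is an unusually good approximation of the generating function by a rational function, and we study such approximations for an arbitrary modular form. Let $\cO$ be the ring of integers of a number field, let $\lambda$ be a prime of $\cO$ above $\ell$, and put $\F:=\cO/\lambda$. Let $w\geq 1$ and $M\geq 4$ be integers with $4\mid M$. We call $f\in\F((q))$ \emph{modular of type $(M,w)$} if
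\begin{equation}\label{type}
f=\overline g/\overline h,\qquad \overline h\neq0,
\end{equation}
where $g,h\in\cO[[q]]$ are holomorphic modular forms on $\Gamma_1(M)$ of integral or half-integral weights at most $w$, and the bar denotes reduction modulo $\lambda$. The two weights need not be equal. Taking for $h$ a power of $\Delta$, we see that this covers every weakly holomorphic form on $\Gamma_1(M)$ with coefficients in $\cO$. We write $\ord$ for the order at $q=0$, and we set $\deg 0:=0$.

\begin{theorem}\label{thmmain}
For each $\varepsilon>0$ there are constants $\kappa=\kappa(\varepsilon)$ and $c=c(\varepsilon)$ with the following property. If $f$ is modular of type $(M,w)$, and if $P,Q\in\F[q]$ satisfy $Q\neq0$ and $P/Q\neq f$, then the following are true:
\begin{itemize}
\item[$(i)$] We have
\[
\ord\left(f-P/Q\right)\leq(2+\varepsilon)\deg P+\kappa\deg Q+(Mw)^c.
\]
\item[$(ii)$] We have
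\[
\ord\left(f-P/Q\right)\leq13\left(\deg P+\deg Q\right)+(Mw)^c.
\]
\end{itemize}
\end{theorem}

The \emph{approximation exponent} $\mu(f)$ of a series $f\notin\F(q)$ is the supremum of those $\mu$ for which
\[
\ord(f-P/Q)\geq\mu\cdot\max(\deg P,\deg Q)
\]
holds for infinitely many fractions $P/Q$.

\begin{corollary}\label{cor}
If $f=\sum_n a(n)q^n$ is modular and non-constant, then $f\notin\F(q)$, and the following are true:
\begin{itemize}
\item[$(i)$] For each $\varepsilon>0$ there is a $\delta=\delta(\varepsilon)>0$ such that, for all large $X$, the sequence $a(n)$ restricted to $[X,(2+\varepsilon)X]$ has no period $t\leq\delta X$. In particular it is not identically zero there.
\item[$(ii)$] We have $\mu(f)\leq26$.
\end{itemize}
\end{corollary}

\begin{remark}
The point of these results is that $2+\varepsilon$, $13$ and $26$ do not depend on $f$ or on $\ell$. A bound depending on $f$ is what one expects from a single modular equation and Mahler's method (see \cite{Ni}). No uniform bound is available for algebraic series in characteristic $\ell$: as in Mahler's counterexample \cite{Ma} to the analogue of Roth's theorem, the series $\sum_{i\geq 0} q^{\ell^{ki}}$ has exponent $\ell^k$ when $\ell^k>2$.
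\end{remark}

\begin{remark}
A full analogue of the theorems of Roth \cite{Ro} and Ridout \cite{Ri} would give $\mu(f)=2$, and would replace $2+\varepsilon$ by $1+\varepsilon$ throughout. This would be a counterpart modulo $\ell$ of Kolchin's problem \cite{Kc} for solutions of algebraic differential equations. We fall short of it, and we do not know whether it is true.
\end{remark}

Here is the idea behind Theorem~\ref{thmmain}. If $P/Q$ approximates $f(q)$, then $P(q^d)/Q(q^d)$ approximates $f(q^d)$ for every $d$. As $d$ runs over divisors of $N$, Sturm's bound shows that the products of the series $f(q^d)$ satisfy a great many linear relations modulo $\lambda$. This produces a multilinear polynomial which vanishes to high order at the point $(f(q^d))_d$, and which is therefore small at the approximating point. Auxiliary polynomials in many variables go back to \cite{Ro}, and the use of the relations between $f(q)$ and $f(q^d)$ for unbounded $d$ is familiar from the proof of the Mahler--Manin conjecture \cite{BDGP}. The difficulty is to show that the small value is not zero, since Roth's lemma is not available here. We choose the integers $d$ so that a suitable derivative of the polynomial has a Taylor expansion with a single term of least order.

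Section 2 contains what we need about modular forms. In Section 3 we choose the integers $d$ and construct the auxiliary polynomial. Theorem~\ref{thmmain} is proved in Section 4, and Theorem~\ref{thmp} and Corollary~\ref{cor} are deduced from it in Section 5.

\section{Preliminaries}
Put $q:=e^{2\pi i\tau}$. If $v\in\frac12\Z$ and $\Gamma\subseteq\Gamma_1(4)$ is a congruence subgroup, then $M_v(\Gamma)$ denotes the space of holomorphic modular forms of weight $v$ on $\Gamma$. In half-integral weight we use the theta multiplier, as in \cite{Sh}.

Suppose that $\Gamma$ contains $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and that $F\in M_v(\Gamma)\cap\cO[[q]]$ has $\overline F\neq0$. Sturm's theorem \cite{St} states that
\begin{equation}\label{sturm}
\ord\overline F\leq\frac{v}{12}\,[\SL_2(\Z):\Gamma].
\end{equation}
There is no restriction on $\lambda$, and the half-integral case follows by applying the integral case to $F^2$.

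Let $\cX$ be a finite non-empty set, and let $(d_x)_{x\in\cX}$ be positive integers which all divide $N$. Let $\rho$ be the product of the primes dividing $N$, and define
\begin{equation}\label{Sdef}
S:=|\cX|\,wM^2\rho N.
\end{equation}
For a polynomial $\Phi\in\F[X_x:x\in\cX]$ and a series $\xi\in\F((q))$, we write $\Phi[\xi]$ for the result of substituting $\xi(q^{d_x})$ for each $X_x$. We call $\Phi$ \emph{multilinear} if it has degree at most one in each variable.

\begin{lemma}\label{lemsturm}
Suppose that $f$ is modular of type $(M,w)$, and let $\Phi$ range over the homogeneous multilinear polynomials of a fixed degree $e$.
\begin{itemize}
\item[$(i)$] The equation $\Phi[f]=0$ is equivalent to a system of at most $S$ homogeneous $\F$-linear equations in the coefficients of $\Phi$.
\item[$(ii)$] If $\Phi[f]\neq0$, then $-S\leq\ord\Phi[f]\leq S$.
\end{itemize}
\end{lemma}

\begin{proof}
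Put $\Gamma:=\Gamma_0(MN)\cap\Gamma_1(M\rho)$. The integers $MN$ and $M\rho$ have the same prime factors, so
\[
[\SL_2(\Z):\Gamma]=\varphi(M\rho)\cdot MN\prod_{p\mid MN}\left(1+\frac1p\right)\leq M^2\rho N.
\]
If $F\in M_v(\Gamma_1(M))$ and $d\mid N$, then $F(d\tau)\in M_v(\Gamma)$. Indeed, the only new character which can appear is $\leg{d}{\bullet}$, in half-integral weight, and its conductor divides $4\rho$.

Let $g$ and $h$ be as in \eqref{type}, with weights $w_1$ and $w_2$, and set $H:=\prod_{x\in\cX}\overline h(q^{d_x})\neq0$. Lifting the coefficients of $\Phi$ to $\cO$, we see that $H\cdot\Phi[f]$ is the reduction of a form in $M_v(\Gamma)\cap\cO[[q]]$, where
\[
v=ew_1+(|\cX|-e)w_2\leq|\cX|\,w.
\]
By \eqref{sturm}, this reduction is zero if its first $S$ coefficients are zero. This gives $(i)$. The same bound applies to $H$ itself. So if $\Phi[f]\neq0$, then $\ord H$ and $\ord(H\cdot\Phi[f])$ both lie in $[0,S]$, and $(ii)$ follows.
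\end{proof}

The next proposition is needed only for the applications. It rests on Voloch's theorem \cite{Vo} that $q$ and the reduction of $j(q)=q^{-1}+744+\cdots$ are algebraically independent over $\overline{\F}_\ell$.

\begin{proposition}\label{propirr}
A non-constant modular series $f$ does not lie in $\F(q)$.
\end{proposition}

\begin{proof}
There is a form $E\in\Z[[q]]$ of level one and positive weight $k$ with $E\equiv1\pmod\ell$. For $\ell\leq3$ take $E_4$, and for $\ell\geq5$ take a suitable integer multiple of $E_{\ell-1}$. With $g,h,w_1,w_2$ as above, the forms
\[
G:=g^{2k}E^{2w_2},\qquad H:=h^{2k}E^{2w_1}
\]
have the same weight, and $\overline G/\overline H=f^{2k}$. The $(n+1)^2$ forms
\[
G^aH^{n-a}E_4^{3b}\Delta^{n-b}\qquad(0\leq a,b\leq n)
\]
on $\Gamma_1(M)$ have a common weight of size $O(n)$. By \eqref{sturm}, their reductions are linearly dependent when $n$ is large. Hence $f^{2k}$ and $\overline j$ are algebraically dependent over $\F$. Since $f$ is non-constant, it is transcendental over $\F$, and so $\overline j$ is algebraic over $\F(f)$. If $f$ were in $\F(q)$, this would contradict Voloch's theorem.
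\end{proof}

\section{Dilations and the auxiliary polynomial}
We need many integers $d_x$ of nearly the same size, with a small common multiple, whose subset sums can be told apart by congruences.

\begin{lemma}\label{lemdil}
Let $A\geq2$ be an integer, let $B_1<\cdots<B_s$ be primes greater than $A$, and let $\theta>0$. There is a constant $c_0$, depending only on these data, with the following property. For each $r\geq1$ there is a set $\cX$, partitioned into $k=rs$ blocks $\cX_1,\dots,\cX_k$ of size $A$, and there are positive integers $T$, $N$ and $(d_x)_{x\in\cX}$, such that the following are true:
\begin{itemize}
\item[$(i)$] For all $x$ we have $T\leq d_x\leq(1+\theta)T$.
\item[$(ii)$] Every $d_x$ divides $N$, and $\rho N\leq c_0\,(B_1\cdots B_s\cdot B_s)^r$.
\item[$(iii)$] For each $i$ there is an integer $\pi_i$ such that the $d_x$ with $x\in\cX_i$ are non-zero and pairwise distinct modulo $\pi_i$, while $\pi_i\mid d_y$ for all $y\in\cX_{i+1}\cup\dots\cup\cX_k$.
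\end{itemize}
\end{lemma}

\begin{proof}
Put
\[
N_0:=(B_1\cdots B_s)^r,\qquad U:=\lceil B_s/\theta\rceil,\qquad T:=2UN_0.
\]
We index the blocks by pairs $(j,b)$ with $1\leq j\leq s$ and $1\leq b\leq r$, and we list them in any order in which $b$ is non-increasing. Define $e(j,b)$ by $B_j^b\leq2^{e(j,b)}<2B_j^b$, and set
\[
D_{j,b}:=N_0\,2^{e(j,b)}B_j^{-b}.
\]
This is an integer in $[N_0,2N_0)$. The block $(j,b)$ consists of the triples $x=(j,b,a)$ with $1\leq a\leq A$. For such $x$ we put $d_x:=D_{j,b}u_x$, where $u_x$ is the least integer with
\[
u_x\equiv a\pmod{B_j}\qquad\text{and}\qquad D_{j,b}u_x\geq T.
\]
Then $d_x<T+2N_0B_s\leq(1+\theta)T$, which is $(i)$.

Since $1\leq u_x\leq2U+B_s$, every $d_x$ divides
\[
N:=N_0\cdot2^{e(s,r)}\cdot\operatorname{lcm}(1,2,\dots,2U+B_s).
\]
The last factor does not depend on $r$ and is divisible by $\rho$. Together with $2^{e(s,r)}<2B_s^r$, this gives $(ii)$.

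For the block $(j,b)$ take $\pi:=B_j^{r-b+1}$. As $B_j$ is odd, it divides $D_{j,b}$ exactly $r-b$ times. The residues $1,\dots,A$ are non-zero and distinct modulo $B_j$, so the $d_x$ in this block are non-zero and distinct modulo $\pi$. A later block has the form $(j,b')$ with $b'<b$, or $(j',b')$ with $j'\neq j$. In both cases the corresponding integer $D$ is divisible by $\pi$. This proves $(iii)$.
\end{proof}

For the rest of this section we fix $\cX$ and the $d_x$ as in Lemma~\ref{lemdil}. For $I\subseteq\cX$ we write
\[
d(I):=\sum_{x\in I}d_x,
\]
and we let $\nu(I)$ be the number of blocks which $I$ meets. The following lemma takes the place of Roth's lemma.

\begin{lemma}\label{lemiso}
Let $\cS$ be a non-empty family of subsets of $\cX$. Then there are $I\in\cS$ and $J\subseteq I$ with $|J|=\nu(I)$ such that
\[
d(I')>d(I)\qquad\text{for all $I'\in\cS$ with $I'\supseteq I\setminus J$ and $I'\neq I$.}
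\]
\end{lemma}

\begin{proof}
Let $\cS_0$ consist of the members of $\cS$ for which $d(\cdot)$ is least. Given $\cS_{i-1}$, choose a set $I_i$ of largest cardinality among the sets $I'\cap\cX_i$ with $I'\in\cS_{i-1}$, and put
\[
\cS_i:=\{I'\in\cS_{i-1}:I'\cap\cX_i=I_i\}.
\]
Then $\cS_k$ has the single member $I:=I_1\cup\dots\cup I_k$. Form $J$ by choosing one element $x_i$ from each non-empty $I_i$.

Suppose that $I'\in\cS$ contains $I\setminus J$ and that $d(I')\leq d(I)$. Then $I'\in\cS_0$ and $d(I')=d(I)$. We show by induction that $I'\in\cS_i$ for all $i$, which gives $I'=I$.

Assume that $I'\in\cS_{i-1}$, and put $I_i':=I'\cap\cX_i$. By the choice of $I_i$ we have $|I_i'|\leq|I_i|$, so there is nothing to prove if $I_i$ is empty. Otherwise $I_i'$ contains $I_i\setminus\{x_i\}$ and at most one further element. The sets $I$ and $I'$ agree on the earlier blocks, so Lemma~\ref{lemdil}\,$(iii)$ gives
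\[
d(I_i')\equiv d(I_i)\pmod{\pi_i}.
\]
Since $d_{x_i}\not\equiv0\pmod{\pi_i}$, there is a further element $x'$, and $d_{x'}\equiv d_{x_i}\pmod{\pi_i}$. Hence $x'=x_i$ and $I_i'=I_i$.
\end{proof}

\begin{proposition}\label{propkey}
Suppose that $f$ is modular of type $(M,w)$, and define $S$ by \eqref{Sdef}. Let $\cM$ be a family of subsets of $\cX$, all of the same cardinality $D$, and let $\cB$ be a non-empty family of subsets of $\cX$. Suppose that
\begin{equation}\label{count}
|\cM|>S\,|\cB|.
\end{equation}
Then there is a set $I\notin\cB$, contained in a member of $\cM$, with the following property. If $P/Q\neq f$ and $Z:=\ord(f-P/Q)>2S$, then
\begin{equation}\label{key}
\nu(I)\,Z\leq(1+\theta)\Big(\big(D-|I|+\nu(I)\big)\deg P+\big(|\cX|-D\big)\deg Q\Big)+S.
\end{equation}
\end{proposition}

\begin{proof}
For $K\subseteq\cX$ write $X^K:=\prod_{x\in K}X_x$. Consider a polynomial $R=\sum_{K\in\cM}c_KX^K$ with unknown coefficients $c_K\in\F$. Its partial derivatives
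\[
R_I:=\sum_{K\in\cM,\ K\supseteq I}c_KX^{K\setminus I}\qquad(I\subseteq\cX)
\]
are homogeneous and multilinear. By Lemma~\ref{lemsturm}\,$(i)$ and \eqref{count}, we may choose $R\neq0$ with $R_I[f]=0$ for all $I\in\cB$. Define
\[
\cS:=\{I\subseteq\cX:R_I[f]\neq0\}.
\]
If $c_K\neq0$, then $R_K=c_K$, so $\cS$ is not empty. Every member of $\cS$ lies outside $\cB$ and is contained in a member of $\cM$. Let $I$ and $J$ be given by Lemma~\ref{lemiso}, and put
\[
I_0:=I\setminus J,\qquad\Phi:=R_{I_0}.
\]

Write $\xi:=P/Q$ and $\psi:=\xi-f$, so that $\ord\psi=Z$. Since $\Phi$ is multilinear, Taylor's formula takes the form
\begin{equation}\label{taylor}
\Phi[\xi]=\sum_{J'\subseteq\cX\setminus I_0}R_{I_0\cup J'}[f]\prod_{x\in J'}\psi(q^{d_x})
\end{equation}
in every characteristic. The term indexed by $J'$ is non-zero exactly when $I_0\cup J'\in\cS$. In that case Lemma~\ref{lemsturm}\,$(ii)$ shows that its order differs from $Z\,d(J')$ by at most $S$. The term indexed by $J$ is non-zero, and by Lemma~\ref{lemiso} every other non-zero term has $d(J')\geq d(J)+1$. As $Z>2S$, the term indexed by $J$ has strictly smaller order than all the others. Therefore $\Phi[\xi]\neq0$, and
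\begin{equation}\label{lower}
\ord\Phi[\xi]\geq Z\,d(J)-S\geq Z\,\nu(I)\,T-S.
\end{equation}

On the other hand, $\Phi$ is homogeneous of degree $D-|I_0|=D-|I|+\nu(I)$ in the variables indexed by $\cX\setminus I_0$. It follows that
\[
\Phi[\xi]\cdot\prod_{x\notin I_0}Q(q^{d_x})
\]
is a non-zero polynomial in $q$. It is a linear combination of products of $D-|I_0|$ factors $P(q^{d_x})$ and $|\cX|-D$ factors $Q(q^{d_x})$. Its order is at least $\ord\Phi[\xi]$ and at most its degree. Hence
\begin{equation}\label{upper}
\ord\Phi[\xi]\leq(1+\theta)T\Big(\big(D-|I|+\nu(I)\big)\deg P+\big(|\cX|-D\big)\deg Q\Big).
\end{equation}
We obtain \eqref{key} by comparing \eqref{lower} with \eqref{upper} and dividing by $T\geq1$.
\end{proof}

\section{Proof of Theorem \ref{thmmain}}
The two parts come from two choices of the parameters in Proposition~\ref{propkey}. In each case $A$, the primes $B_j$ and $\theta$ are fixed independently of $f$, and only $r$ depends on $(M,w)$. The constants $c_1,c_2,\dots$ depend at most on $\varepsilon$. We write $Z:=\ord(f-P/Q)$.

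\begin{proof}[Proof of $(i)$]
Choose an integer $s\geq4$ with $\frac1s+\frac4{s-2}\leq\varepsilon$, and put
\[
\theta:=\frac1s,\qquad A:=2\cdot s^{s^2}(s+1)^s\,2^{s(s+1)}.
\]
By Bertrand's postulate there are primes $A<B_1<\dots<B_s\leq2^sA$. We apply Lemma~\ref{lemdil} with these data. There are $k=rs$ blocks, and
\begin{equation}\label{S1}
S\leq c_1\,r\,wM^2\,(2^sA)^{(s+1)r}.
\end{equation}

Let $\cM$ consist of the sets having exactly $s$ elements in each block, so that $D=sk=s^2r$. Put
\[
L:=D-(s+2)r=(s-2)(s+1)r,
\]
and let $\cB$ consist of the sets having at most $s$ elements in each block and fewer than $L$ elements in all. Then
\[
|\cM|=\binom As^k\geq\left(\frac As\right)^{sk},\qquad|\cB|\leq(s+1)^kA^L.
\]
For the second bound, first choose the number of elements in each block and then choose the elements. From \eqref{S1} and the definition of $A$ we find that
\[
\frac{|\cM|}{S\,|\cB|}\geq\frac{A^{(s+2)r}}{\big(s^{s^2}(s+1)^s\big)^r\cdot c_1\,r\,wM^2\,(2^sA)^{(s+1)r}}=\frac{2^r}{c_1\,r\,wM^2}.
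\]
Let $r$ be the least positive integer for which the right side exceeds $1$. Then \eqref{count} holds. Moreover $r\leq c_2\log(Mw)$, and so $2S\leq(Mw)^{c_3}$ by \eqref{S1}.

The set $I$ provided by Proposition~\ref{propkey} has at most $s$ elements in each block and is not in $\cB$. Thus $|I|\geq L$, which gives
\[
D-|I|\leq(s+2)r,\qquad\nu(I)\geq\frac{|I|}s\geq\frac{(s-2)(s+1)r}s.
\]
Consequently
\[
(1+\theta)\,\frac{D-|I|+\nu(I)}{\nu(I)}\leq\frac{s+1}s+\frac{s+2}{s-2}\leq2+\varepsilon,
\qquad
(1+\theta)\,\frac{|\cX|-D}{\nu(I)}\leq\frac{As}{s-2}\leq2A.
\]
If $Z>2S$, then \eqref{key} now gives
\[
Z\leq(2+\varepsilon)\deg P+2A\deg Q+2S,
\]
and this inequality is trivial if $Z\leq2S$. So $(i)$ holds with $\kappa=2A$.
\end{proof}

\begin{proof}[Proof of $(ii)$]
This time take $A=10$, $(B_1,B_2,B_3)=(11,13,17)$ and $\theta=1/200$. There are $3r$ blocks, and $|\cX|=30r$. Since $11\cdot13\cdot17^2=41327<2^{15.34}$, we have
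\[
S\leq c_4\,r\,wM^2\,2^{15.34r}.
\]
Let $\cM$ consist of all subsets of $\cX$ of cardinality $D=15r$, and let $\cB$ consist of the subsets which meet fewer than $1.161r$ blocks. Then
\[
|\cM|\geq\frac{2^{30r}}{30r+1},\qquad|\cB|\leq2^{3r}\cdot2^{11.61r},
\]
and therefore
\[
\frac{|\cM|}{S\,|\cB|}\geq\frac{2^{0.05r}}{c_5\,r^2\,wM^2}.
\]
As before, we can choose $r$ so that \eqref{count} holds and $2S\leq(Mw)^{c_6}$. The set $I$ of Proposition~\ref{propkey} satisfies $1.161r\leq\nu(I)\leq|I|$. Hence \eqref{key}, together with the trivial case $Z\leq 2S$, gives
\[
Z\leq\frac{1.005\cdot15}{1.161}\,(\deg P+\deg Q)+2S\leq13(\deg P+\deg Q)+2S.\qedhere
\]
\end{proof}

\section{Proofs of Theorem \ref{thmp} and Corollary \ref{cor}}

\begin{proof}[Proof of Theorem \ref{thmp}]
The two alternatives exclude each other, so we assume that both fail and bound $X$. Define
\[
F(\tau):=\sum_{n\equiv\beta\ (\mathrm{mod}\ t)}p(n)q^{24n-1}.
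\]
Put $\zeta:=e^{2\pi i/t}$. For $0\leq a<t$, the series
\[
\eta_a(\tau):=q\prod_{n\geq1}\left(1-\zeta^{an}q^{24n}\right)
\]
is a constant multiple of the translate of $\eta(24\tau)\in M_{1/2}(\Gamma_1(576))$ by $a/24t$. Here $\eta$ is Dedekind's eta-function. Hence $\eta_a\in M_{1/2}(\Gamma_1(M))$ with $M:=576\cdot(24t)^2$. We have
\[
F=\frac1t\sum_{a=0}^{t-1}\frac{\zeta^{-a\beta}}{\eta_a}.
\]
The product $h:=\prod_a\eta_a$ has weight $t/2$, integer coefficients and leading coefficient $1$. The last formula shows that $Fh\in M_{(t-1)/2}(\Gamma_1(M))$.

Since $(i)$ fails, there are a prime $\ell$ and an integer $e\geq0$ such that $\ell^{e+1}\mid m$, and such that $\ell^e$ is the exact power of $\ell$ dividing all coefficients of $F$. Let
\[
f=\sum_n a(n)q^{24n-1}\in\F_\ell((q))
\]
be the reduction of $\ell^{-e}F$. Taking $g:=\ell^{-e}Fh$ in \eqref{type}, we see that $f$ is modular of type $(M,t)$. It is non-zero and has no constant term, so $f\notin\F_\ell(q)$ by Proposition~\ref{propirr}.

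Since $(ii)$ fails, there is a $b\in\F_\ell$ with $a(n)=b$ for all $n\equiv\beta\pmod t$ in $[X,(2+\varepsilon)X]$. Let $n_0$ be the least integer with $n_0\geq X$ and $n_0\equiv\beta\pmod t$, and write
\[
\sum_{n<X}a(n)q^{24n-1}+\frac{b\,q^{24n_0-1}}{1-q^{24t}}=\frac PQ,\qquad Q:=q\left(1-q^{24t}\right).
\]
Then
\[
\deg P\leq24(X+t),\qquad\ord(f-P/Q)\geq24(2+\varepsilon)X-1.
\]
Theorem~\ref{thmmain}\,$(i)$, applied with $\varepsilon/2$ in place of $\varepsilon$, gives
\[
24(2+\varepsilon)X-1\leq24\left(2+\frac\varepsilon2\right)(X+t)+\kappa\,(24t+1)+\left(24^4t^3\right)^{c'},
\]
where $\kappa$ and $c'$ depend only on $\varepsilon$. It follows that $X<(2t)^c$ for a suitable $c=c(\varepsilon)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Proposition~\ref{propirr} shows that $f\notin\F(q)$. Part $(ii)$ then follows at once from Theorem~\ref{thmmain}\,$(ii)$.

For $(i)$, choose $v\geq0$ with $q^vf\in\F[[q]]$, and suppose that $a(n)$ has period $t\leq X$ on $[X,(2+\varepsilon)X]$. Write
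\[
\sum_{n<X}a(n)q^n+\frac1{1-q^t}\sum_{X\leq n<X+t}a(n)q^n=\frac PQ,\qquad Q:=q^v\left(1-q^t\right).
\]
Then $\deg P\leq X+t+v$ and $\ord(f-P/Q)\geq(2+\varepsilon)X$. Applying Theorem~\ref{thmmain}\,$(i)$ with $\varepsilon/2$, we obtain
\[
\frac\varepsilon2\,X\leq\left(2+\frac\varepsilon2+\kappa\right)t+C,
\]
where $C$ depends only on $f$ and $\varepsilon$. If $t\leq\delta X$ with $\delta:=\varepsilon/(8+2\varepsilon+4\kappa)$, then $X\leq4C/\varepsilon$, as required.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AO} S. Ahlgren and K. Ono, \emph{Congruence properties for the partition function}, Proc. Natl. Acad. Sci. USA \textbf{98} (2001), 12882--12884.

\bibitem{BDGP} K. Barr\'e-Sirieix, G. Diaz, F. Gramain and G. Philibert, \emph{Une preuve de la conjecture de Mahler--Manin}, Invent. Math. \textbf{124} (1996), 1--9.

\bibitem{BGS} J. Bella\"iche, B. Green and K. Soundararajan, \emph{Nonzero coefficients of half-integral weight modular forms mod $\ell$}, Res. Math. Sci. \textbf{5} (2018), Paper No. 6.

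\bibitem{Ko} O. Kolberg, \emph{Note on the parity of the partition function}, Math. Scand. \textbf{7} (1959), 377--378.

\bibitem{Kc} E. R. Kolchin, \emph{Rational approximation to solutions of algebraic differential equations}, Proc. Amer. Math. Soc. \textbf{10} (1959), 238--244.

\bibitem{Ma} K. Mahler, \emph{On a theorem of Liouville in fields of positive characteristic}, Canad. J. Math. \textbf{1} (1949), 397--400.

\bibitem{Ne} M. Newman, \emph{Periodicity modulo $m$ and divisibility properties of the partition function}, Trans. Amer. Math. Soc. \textbf{97} (1960), 225--236.

\bibitem{Ni} Ku. Nishioka, \emph{Mahler functions and transcendence}, Lecture Notes in Math. \textbf{1631}, Springer, 1996.

\bibitem{On1} K. Ono, \emph{Parity of the partition function in arithmetic progressions}, J. Reine Angew. Math. \textbf{472} (1996), 1--15.

\bibitem{On2} K. Ono, \emph{Prescribing the parity of partition numbers}, arXiv:2612.23506.

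\bibitem{OS} K. Ono and A. Swaminathan, \emph{Parity of the partition function in quadratic progressions}, with an appendix by Q.-Y. Zheng, arXiv:2509.09553.

\bibitem{PS} T. R. Parkin and D. Shanks, \emph{On the distribution of parity in the partition function}, Math. Comp. \textbf{21} (1967), 466--480.

\bibitem{Ra} C.-S. Radu, \emph{A proof of Subbarao's conjecture}, J. Reine Angew. Math. \textbf{672} (2012), 161--175.

\bibitem{Ri} D. Ridout, \emph{Rational approximations to algebraic numbers}, Mathematika \textbf{4} (1957), 125--131.

\bibitem{Ro} K. F. Roth, \emph{Rational approximations to algebraic numbers}, Mathematika \textbf{2} (1955), 1--20.

\bibitem{Sh} G. Shimura, \emph{On modular forms of half integral weight}, Ann. of Math. (2) \textbf{97} (1973), 440--481.

\bibitem{St} J. Sturm, \emph{On the congruence of modular forms}, in: Number theory (New York, 1984--1985), Lecture Notes in Math. \textbf{1240}, Springer, 1987, 275--280.

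\bibitem{Vo} J. F. Voloch, \emph{Transcendence of elliptic modular functions in characteristic $p$}, J. Number Theory \textbf{58} (1996), 55--59.

\bibitem{Wa} L. Wang, \emph{New lower bounds for even and odd values of the partition function}, arXiv:2611.10899.

\end{thebibliography}

\end{document}
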